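\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Proj}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\IV}{\mathrm{IV}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}

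\title{Equations for Hilbert modular surfaces of arbitrary discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give equations over $\Q$, in closed form, for the Hilbert modular surface $Y_-(D)$ and its map to $\A_2$, for every discriminant $D\ge5$. The model is biregular away from products of elliptic curves and Jacobians of bielliptic curves, and the same equations detect real multiplication over any field of characteristic not $2$. The main point is that $Y_-(D)$ is the double cover of the Humbert surface defined by the determinant of the second cohomology of a K3 surface. As a further application we write $Y_-(D)$ as a double plane for the fundamental discriminants $104$, $120$, $140$, $165$ and $168$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sO_D$ be the quadratic ring of discriminant $D>0$. The Hilbert modular surface $Y_-(D)$ classifies principally polarized abelian surfaces with an embedding of $\sO_D$ into the Rosati-invariant endomorphisms that extends to no larger order. (We do not add the cusps.) It is defined over $\Q$, and is a double cover of the Humbert surface $\sH_D\subset\A_2$. Elkies and Kumar \cite{EK} found birational models over $\Q$ for the thirty fundamental discriminants with $1<D<100$, by a separate computation for each. Our purpose is to remove the restriction on $D$.

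The equations are short. Put
\[
P=t^3+p_2t^2+p_4t+p_6,\qquad \Delta=q\,\disc_t(P^2+4qt),
\]
and consider the following identity among polynomials $u,v,w$ in $t$:
\begin{equation}\label{eq:main}
\begin{aligned}
D&=4m:& w^2&=u^4+Pu^2v^2-qtv^4,&&\text{$u,w$ monic of degrees $m,2m$, }\ \deg v\le m-2;\\
D&=4m+1:& w^2&=qu^4+Pu^2v^2-tv^4,&&\text{$u,v$ monic of degrees $m-1,m$, }\ \deg w\le 2m.
\end{aligned}
\end{equation}
Comparing coefficients gives $D$ equations in $D+3$ unknowns. We prove in Theorem~\ref{thm:main} that for every $D\ge5$ these equations, together with
\[
z^2=\Delta,\qquad z\Res(u,v)\ne0,
\]
define in a weighted projective space a specific dense open subset of $Y_-(D)$. When $D$ is not fundamental, the surfaces $Y_-(D/n^2)$ appear as the other connected components. The Igusa invariants of the associated curve of genus $2$ are
\[
(J_2:J_4:J_6:J_{10})=(p_2:p_4/8:p_6/16:q/1024).
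\]
Theorem~\ref{thm:fields} is the corresponding statement for a single curve over any field of characteristic not $2$.

As in \cite{EK}, we pass from an abelian surface to a K3 surface $X$ by a Shioda--Inose structure. The identity \eqref{eq:main} says that an elliptic fibration on $X$ has a section of height $D/2$. That such a section characterizes the Humbert surface is known from \cite{EK,K2}. The double cover is found there by listing candidates for the branch locus and the twist, and eliminating all but one by counting points over finite fields. We show instead that it is always given by the determinant of the Galois action on $H^2(X)$, and we evaluate this determinant by local root numbers.

The determinant can be computed on any elliptic fibration of $X$, so it also yields small models without neighbor steps or point counts. We obtain equations in the format of \cite{EK}, as double covers of the plane, for $D=104$, $120$, $140$, $165$ and $168$. For instance, $Y_-(104)$ is birational over $\Q$ to
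\[
z^2=(1-g^2-h^2)\bigl(64g^4-(13h^4-8h^3+8h^2-96h+144)g^2+(h^3-h^2+4)^2(2h^2-6h+5)\bigr).
\]
For these five double planes the moduli interpretation is given by a family of K3 surfaces; we do not expand the Igusa invariants in the plane coordinates.

As far as we know, no model of $Y_-(D)$ over $\Q$ has been published for a nonsquare $D>100$; the families of curves in \cite{CFM}, for example, are built on the list in \cite{EK}. Kumar \cite{K2} treated $D=n^2$ for $n\le11$, and some further squares are known from work on congruences of elliptic curves, such as Fisher's for $n=13,17$ \cite{F1,F2}. Gruenewald \cite{Gr} computed Humbert surfaces from Fourier expansions, one discriminant at a time. The closest uniform results are those of Birkenhake and Wilhelm \cite{BW} and of Mistry and Sreekantan \cite{MiS}, which extend Humbert's criteria by rational curves in the Kummer plane. They concern Humbert surfaces over $\C$, and their converse statements give some discriminant at most $D$. The elliptic fibration that we use occurs in \cite{K1,CD,MS}. The determinant of $H^2$ of a K3 surface was studied by Costa, Elsenhans and Jahnel \cite{CEJ} in connection with jumps of the Picard number.

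Section~\ref{sec:det} computes the determinant for an elliptic surface. Section~\ref{sec:K3} uses it to find the field of definition of the Shioda--Inose isometry, and Section~\ref{sec:all} proves the theorems for arbitrary $D$. Section~\ref{sec:method} explains how to obtain double planes, and the remaining sections treat the five discriminants.

\section{Determinants of elliptic surfaces}\label{sec:det}

In this section $K$ is finitely generated over $\Q$. We identify quadratic characters of its Galois group with elements of $K^*/K^{*2}$, and write $\sim$ for equality modulo squares. For a smooth projective surface $X$ over $K$, the Galois representation $H^2(X_{\bar K},\Q_2(1))$ is orthogonal. We denote its determinant by $\delta(X)\in K^*/K^{*2}$.

\subsection{Root numbers}

Let $X\to\Proj^1_K$ be a relatively minimal elliptic surface with a section and nonconstant $j$-invariant. To each closed point $\p$ with singular fiber we attach a square class $\kappa_\p$ of the residue field $K(\p)$:
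\[
\begin{array}{c|cccc}
\text{fiber}&\I_n&\II,\ \II^*,\ \I_n^*&\III,\ \III^*&\IV,\ \IV^*\\ \hline
\kappa_\p&-c_6&-1&-2&-3
\end{array}
\]
Here $c_6$ belongs to a minimal equation. If a cubic or quartic model reduces to the nodal curve $y^2=(x-x_0)^2g(x)$, then $\kappa_\p\sim g(x_0)$. The components of a fiber $\I_n$ with $n\ge3$ have field of definition $K(\p)(\sqrt{\kappa_\p})$.

\begin{proposition}\label{prop:root}
Suppose that all components of the reducible fibers are defined over $K$. Let $d$ be the discriminant of the algebra $\prod K(\p)$, the product being over the multiplicative fibers. Then
\[
\delta(X)\sim d\prod_\p\Nm_{K(\p)/K}\kappa_\p .
\]
\end{proposition}

\begin{proof}
After spreading out, Chebotarev's theorem reduces us to the same formula over a finite field of characteristic at least $5$. Let $V\subset H^2(X_{\bar K},\Q_2(1))$ be the orthogonal complement of the zero section and the fiber components, so that $\delta(X)=\det V$. The $L$-function of the generic fiber is, up to normalization, the characteristic polynomial of the Frobenius $\phi$ on $V$. Hence the sign of its functional equation is $\det(-\phi\mid V)$.

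This sign is the product of the local root numbers \cite{De}. By Rohrlich's formulas \cite[Theorem 3.1]{CCH}, the root number at $\p$ is $\chi_\p(\kappa_\p)$ for additive reduction and $-\chi_\p(\kappa_\p)$ for multiplicative reduction, where $\chi_\p$ is the quadratic character of the residue field. Since $\dim V$ is the degree of the conductor minus $4$, we obtain
\[
\det(\phi\mid V)=\prod_{\p\text{ multiplicative}}(-1)^{\deg\p-1}\ \prod_\p\chi_\p(\kappa_\p).
\]
The first product is the quadratic character of $d$, and $\chi_\p(\kappa_\p)$ is that of $\Nm\kappa_\p$.
\end{proof}

\subsection{Fibrations with a section of order two}

For these fibrations most of the norms cancel. The product of symbols in the next proof is taken from the Dokchitsers' root number formula for a $2$-isogeny \cite{DD}.

\begin{lemma}\label{lem:two}
In Proposition~\ref{prop:root}, let $X$ be a K3 surface $y^2=x(x^2+ax+b)$, with $a,b$ regarded as binary forms of degrees $4,8$. Put $b'=a^2-4b$. Suppose that $b$ is nonzero at each multiple root of $b'$, except possibly at one point $t_0$ where both $b$ and $b'$ vanish to order exactly $2$. Then
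\[
\delta(X)\sim d'\,b_2\prod\kappa_\p .
\]
Here $d'$ is the discriminant of the radical of $b'$, the product is over the multiple roots of $b'$ other than $t_0$, and $b_2$ is the coefficient of $(t-t_0)^2$ in $b$ (omitted if there is no $t_0$).
\end{lemma}

\begin{proof}
A singular fiber over an irrational point is irreducible, so it is an $\I_1$ at a root of $b'$. Thus $d\sim d'$. Let $\partial_\p$ be the tame symbol and put $\rho_\p=\partial_\p(a,-b)\,\partial_\p(-2a,b')$. By Weil reciprocity $\prod\Nm\rho_\p=1$, so we may replace each $\kappa_\p$ by $\kappa_\p\rho_\p$. The square class of $\rho_\p$ can be computed on a minimal equation, and there are four cases.

If $bb'$ is a unit, then $\rho_\p\sim(-bb')^{\ord a}\sim1$. If $b$ and $b'$ have simple zeros, the fiber has type $\III$ and $\rho_\p\sim-2=\kappa_\p$. If $a$ is a unit and $n=\ord(bb')>0$, then $\kappa_\p\sim a$ at a zero of $b$ and $\kappa_\p\sim-2a$ at a zero of $b'$, so $\kappa_\p\rho_\p\sim\kappa_\p^{n+1}$. This is the stated contribution, because $\kappa_\p\sim1$ whenever the fiber has at least three components. Finally, the fiber at $t_0$ is $\I_0^*$, and $\kappa_\p\rho_\p\sim b_2b_2'$, where $b'_2$ is defined like $b_2$. Here $b_2'$ is a square since the components are defined over $K$.
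\end{proof}

We shall apply the lemma to curves $y^2=q_1q_2$ over $K(t)$ with a rational point, where $q_1,q_2$ are quadratic polynomials. Such a curve has a Weierstrass equation as above, with
\begin{equation}\label{eq:jac}
b=\Res(q_1,q_2),\qquad b'=\disc q_1\cdot\disc q_2 .
\end{equation}

\section{Elliptic K3 surfaces and curves of genus $2$}\label{sec:K3}

\subsection{The surfaces $X_{P,q}$}

Over a field of characteristic not $2$, let $X_{P,q}$ be the elliptic K3 surface
\[
y^2=x(x^2+Px-qt),\qquad q\ne0 .
\]
It has a fiber $\I_{10}^*$ at $\infty$ and a fiber $\I_2$ or $\III$ at $0$. The other singular fibers lie over roots of $P^2+4qt$, and they are all irreducible exactly when $\Delta\ne0$. The zero section $O$, the section $T=(0,0)$ and the components over $0$ and $\infty$ span a lattice $L$ of rank $17$ and discriminant $2$. Each of these curves is defined over the ground field, because $T$ meets one of the two far simple components at $\infty$.

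If $\Delta\neq0$ and the ground field is as in Section~\ref{sec:det}, then
\begin{equation}\label{eq:delta}
\delta(X_{P,q})\sim\Delta .
\end{equation}
By specialization it suffices to check this for generic $P,q$. Then $\kappa_\infty=-1$, $\kappa_0\sim p_6$, and $\kappa\sim-2P$ at the six roots of $P^2+4qt$. The product of the values of $P$ at these roots is $\Res(P,4qt)=-64q^3p_6$, so Proposition~\ref{prop:root} gives \eqref{eq:delta}.

A K3 surface with fibers $\II^*$ and $\III^*$ over $\infty$ and $0$ has an equation
\begin{equation}\label{eq:E8E7}
y^2=\xi^3+\tau^3(a\tau+a')\xi+\tau^5(b''\tau^2+b\tau+b'),\qquad a'b''\ne0 .
\end{equation}
The substitution $\xi=\tau^2(t-b'/a')$, $\tau=x/b''$ identifies it, over the same field, with $X_{P,q}$, where $P(t+b'/a')=t^3+at+b$ and $q=-a'b''$. Kumar \cite{K1} proved that for
\[
(a,a',b'',b,b')=\bigl(-I_4/12,\,-1,\,I_{10}/4,\,(I_2I_4-3I_6)/108,\,I_2/24\bigr)
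\]
the complex surface $X$ given by \eqref{eq:E8E7} has a Shioda--Inose structure with the Jacobian $A$ of the curve with Igusa--Clebsch invariants $I_2,I_4,I_6,I_{10}$. That is, there are rational maps $\pi_X,\pi_A$ of degree $2$ from $X$ and $A$ to the Kummer surface of $A$, and $\frac12\pi_A^*\pi_{X*}$ is a Hodge isometry of transcendental lattices $T_X\to T_A$, with inverse $\frac12\pi_X^*\pi_{A*}$.

Igusa's invariants of a binary sextic $f$ are polynomials over $\Z[1/2]$ in its coefficients \cite{Ig}, and satisfy
\[
I_2=8J_2,\quad I_4=4J_2^2-96J_4,\quad I_6=8J_2^3-160J_2J_4-576J_6,\quad I_{10}=4096J_{10}.
\]
So, allowing a scale factor $\lambda\ne0$, Kumar's surface is $X_{P,q}$ with
\begin{equation}\label{eq:igusa}
(p_2,p_4,p_6,q)=(\lambda J_2,\ 8\lambda^2J_4,\ 16\lambda^3J_6,\ 1024\lambda^5J_{10}).
\end{equation}
The factor $\lambda$ twists the surface quadratically and multiplies $\Delta$ by $\lambda^{35}$.

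\subsection{Sections}

We write $\NS$ for the geometric N\'eron--Severi lattice. The \emph{height} of a class in $\NS(X)/L$ is minus the square of its projection to $L^\perp$. We define the height on $\NS(A)/\Z\theta$ in the same way, where $\theta$ is the principal polarization.

\begin{lemma}\label{lem:sections}
Let $X=X_{P,q}$ be defined over a field $k$ of characteristic not $2$, with $\Delta\ne0$, and let $D\ge5$. The Galois-invariant classes of height $D/2$ in $\NS(X)/L$ correspond bijectively to the solutions of \eqref{eq:main} over $k$ with $u,v$ coprime. A solution gives the section
\begin{equation}\label{eq:section}
(x,y)=(cu^2/v^2,\ cuw/v^3),\qquad c=1\text{ for even }D,\quad c=q\text{ for odd }D .
\end{equation}
\end{lemma}

\begin{proof}
The group $\NS(X)/L$ is the Mordell--Weil group modulo $T$. For a section $R\neq O,T$ we have $x(R)\,x(R+T)=-qt$. So each nonzero class has a unique representative $R$ with $\ord_0x\le0$, and $R$ is defined over $k$ if the class is invariant. It meets the identity component at $0$. The Weierstrass equation shows that $x$ has even order at every finite place. Hence $x=cu^2/v^2$ with $c\in k^*$ and $u,v$ monic and coprime.

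Put $e=\deg u-\deg v$. The terms of $x^3+Px^2-qtx$ have degrees $6e$, $4e+3$ and $2e+1$, and their sum is a square. This leaves two possibilities: either $e\ge2$ and $c$ is a square, or $e=-1$ and $c=q$. We use Shioda's height formula \cite{Sh}. In the first case $R$ meets the identity component at $\infty$ and $R\cdot O=\deg u-2$, so the height is $2\deg u$. We absorb $\sqrt c$ into $v$, with the unique sign that makes $w$ monic. In the second case $R$ meets a far component and $R\cdot O=\deg v$, so the height is $4+2\deg v-7/2$. Thus $D=4\deg u$ or $D=4\deg v+1$, and substituting \eqref{eq:section} in the Weierstrass equation gives \eqref{eq:main}.

Conversely, a coprime solution has $u(0)\ne0$, since otherwise $w^2$ would have a simple zero at $0$. So \eqref{eq:section} is the chosen representative of its class.
\end{proof}

Formula \eqref{eq:section} defines a section of the smooth surface over any ring in which $2\Delta\Res(u,v)$ is invertible. Indeed, the point $(cu^2v:cuw:v^3)$ stays in the smooth locus of the Weierstrass model, except at $t=\infty$ for odd $D$. There the functions $t^2x$, $ty$, $1/t$ give a chart of $X$ along the far components, and they are regular on the section.

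\subsection{The field of definition of the Shioda--Inose isometry}

Let $B$ be the scheme over $\Z[1/2]$ of triples $(f,\lambda,z)$, where $f$ is a binary sextic, $\lambda$ and $z$ are invertible, and $z^2=\Delta$ with $P,q$ given by \eqref{eq:igusa}. The map $(f,\lambda,z)\mapsto(f,z/\lambda^{17})$ identifies $B$ with an open subscheme of $\mathbb A^7\times\Gm$, so $B$ is regular and connected. It carries the Jacobian $A$ of $y^2=f$. It also carries the smooth family $X=X_{P,q}$, since the two singular points of the Weierstrass model have constant type. Let $V_X=L^\perp$ and $V_A=\theta^\perp$, taken in $H^2(\,\cdot\,,\Z_2(1))$. These are lisse sheaves of rank $5$ on $B$.

\begin{proposition}\label{prop:SI}
There is an isometry $\iota\colon V_X\to V_A$ of sheaves on $B$ which induces at every geometric point a height-preserving isomorphism
\[
\NS(X)/L\cong\NS(A)/\Z\theta .
\]
On $B(\C)$ it comes from an isomorphism of variations of integral Hodge structure.
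\end{proposition}

\begin{proof}
Let $F$ be the function field of $B$, and embed $\bar F$ in $\C$. At this point $\NS(A)=\Z\theta$, and hence $\NS(X)=L$. Kumar's theorem gives an isometry $\iota$ of the stalks, such that $\iota$ and $\iota^{-1}$ are induced by algebraic cycles over $\bar F$ with coefficients in $\Z[1/2]$. A Galois conjugate of $\iota$ is induced by the conjugate cycle, so it too is a rational Hodge isometry. The Hodge group of $T_A$ is the full special orthogonal group, so this conjugate is $\pm\iota$. Thus Galois acts on $\iota$ through a quadratic character $\chi$.

Now take determinants. Since $H^2(A)=\bigwedge^2H^1(A)$ and $\det H^1(A)=\Z_2(-2)$, the character $\det V_A$ is trivial. Therefore
\[
\chi=\chi^5=\det V_X=\delta(X)\sim\Delta=z^2
\]
by \eqref{eq:delta}. So $\iota$ is Galois-invariant, and it extends over the normal scheme $B$.

Given any other point of $B$, choose a discrete valuation ring dominating its local ring, in a finite extension of $F$ over which the cycles are defined. Specializing the cycles \cite[\S20.3]{Fu} shows that $\iota^{\pm1}$ are induced by $\Z[1/2]$-cycles at that point as well. The projections to $L^\perp$ and $\theta^\perp$ have denominator $2$, so $\iota$ identifies the two quotients after inverting $2$. It also identifies the duals $V_X^*$ and $V_A^*$. By the Kummer sequence $\NS\otimes\Z_2$ is saturated in $H^2$, so $\NS(X)/L=(\NS(X)/L)[1/2]\cap V_X^*$, and likewise for $A$. This gives the isomorphism. Finally, on the connected manifold $B(\C)$ the map $\iota$ is flat, integral at one point, and induced by a cycle at every point.
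\end{proof}

\section{Hilbert modular surfaces of arbitrary discriminant}\label{sec:all}

Fix a discriminant $D\ge5$. By \emph{real multiplication by $\sO_D$} we mean any embedding of this ring into the Rosati-invariant endomorphisms.

\begin{theorem}\label{thm:fields}
Let $C\colon y^2=f$ be a curve of genus $2$ over a field $k$ of characteristic not $2$. Define $P,q$ by \eqref{eq:igusa}, suppose that $\Delta\ne0$, and choose $\lambda\in k^*$ so that $\Delta$ is a square. Then the real multiplications by $\sO_D$ on the Jacobian of $C$ that are defined over $k$ are in bijection with the solutions $u,v,w\in k[t]$ of \eqref{eq:main} with $u,v$ coprime.
\end{theorem}

\begin{proof}
The polarization identifies $\NS(A)$ with the Rosati-invariant endomorphisms. The endomorphism attached to $\xi$ is a root of $x^2-(\xi\cdot\theta)x+\xi^2/2$, whose discriminant is twice the height of $\xi$. A class of height $D/2$ in $\NS(A)/\Z\theta$ has a unique lift with $\xi\cdot\theta=D$. Sending $(D+\sqrt D)/2$ to this lift identifies such classes with real multiplications by $\sO_D$. A square root of $\Delta$ gives a point of $B(k)$, at which the isomorphism of Proposition~\ref{prop:SI} is Galois-equivariant. Now apply Lemma~\ref{lem:sections}.
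\end{proof}

Up to a linear substitution, $P^2+4qt$ is the Satake sextic of $C$. In characteristic $0$ its discriminant vanishes exactly when $C$ has an involution other than the hyperelliptic one \cite[\S2]{MS}. Let $Y_-(D)^\circ$ be the open subset of $Y_-(D)$ consisting of Jacobians of curves with no such involution. It is the complement of the preimage of $\sH_1\cup\sH_4$, so it is dense.

Let $Z_D$ be the affine scheme over $\Q$ with coordinates $p_2,p_4,p_6,q,z$ and the coefficients of $u,v,w$, defined by
\[
\text{the identity \eqref{eq:main}},\qquad z^2=\Delta,\qquad z\Res(u,v)\ne0 .
\]
Give $t,p_i,q,z$ the weights $2,i,10,35$. Give the coefficients of $u,v,w$ the weights that make \eqref{eq:main} homogeneous of weight $2D$; these are positive integers. This defines an action of $\Gm$ on $Z_D$.

\begin{theorem}\label{thm:main}
For every discriminant $D\ge5$, the scheme $Z_D$ is smooth of dimension $3$, and there is an isomorphism over $\Q$
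\[
Z_D/\Gm\ \cong\ \coprod_n Y_-(D/n^2)^\circ ,
\]
where $n\ge1$ runs over the integers for which $D/n^2$ is a discriminant greater than $4$. The map to $\A_2$ is given by $(J_2:J_4:J_6:J_{10})=(p_2:p_4/8:p_6/16:q/1024)$. In particular $Z_D/\Gm\cong Y_-(D)^\circ$ when $D$ is fundamental. In general $Y_-(D)^\circ$ is the component on which the section \eqref{eq:section} is indivisible modulo torsion.
\end{theorem}

\begin{proof}
We work over $\C$ until the last step. Let $Y$ be the right-hand side. Its points are the isomorphism classes of curves with $\Delta\ne0$, together with a real multiplication by $\sO_D$ on the Jacobian. The index $n$ is the divisibility of the corresponding class in $\NS(A)/\Z\theta$.

First we compare points. The group $G=\GL_2\times\Gm$ acts on $B$ by
\[
(f,\lambda,z)\mapsto\bigl(f\circ g,\ s^2\det(g)^{-6}\lambda,\ s^{35}z\bigr).
\]
The action lifts to the curves through $g$, and to the K3 surfaces through $(t,x,y)\mapsto(s^2t,s^6x,s^9y)$. It preserves $\iota$, because $G$ is connected. Its orbits are the isomorphism classes of curves, and every isomorphism of curves comes from $G$.

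Let $S$ be the smooth variety of triples $(P,q,z)$ with $z^2=\Delta\ne0$. Then $\Gm$ acts freely on $S$, except for stabilizers $\mu_5$ where $P=t^3$. By Bolza's classification, a curve with $\Delta\neq0$ has automorphism group of order $2$, except for $y^2=x^5+1$. This curve has $P=t^3$, and its automorphisms of order $5$ induce the stabilizer $\mu_5$. It follows that $B\to S$ is a principal bundle under $\GL_2/\mu_6$. Put $\tilde Z=B\times_SZ_D$. By Theorem~\ref{thm:fields} and the $G$-invariance of $\iota$ we get bijections
\begin{equation}\label{eq:bij}
Z_D(\C)/\C^*=\tilde Z(\C)/G(\C)=Y(\C).
\end{equation}

Next we prove smoothness. The scheme $\tilde Z$ is cut out by $D$ equations in an open subset of $B\times\mathbb A^{D-1}$, so it suffices to bound the dimension of its tangent spaces by $\dim B-1$. A tangent vector gives a first-order deformation of $X$ together with its section $R$. If its image in the tangent space of $B$ is zero, then $R$ does not move, since its normal bundle has degree $-2$. Then $u/v$ and $w/v^2$ do not move. As $u$ is monic and prime to $v$, the vector is zero. So the tangent space of $\tilde Z$ embeds in the space of directions in $B$ along which $\iota(R)$ remains of type $(1,1)$. This is a nontrivial linear condition on the tangent space of the Siegel upper half space. The period map of $B$ is a submersion, by the local Torelli theorem in genus $2$, and the bound follows. Thus $\tilde Z$ and $Z_D$ are smooth, and $\dim Z_D=3$.

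Finally, the class of $R$ is locally constant on $\tilde Z$, so the map $Z_D\to Y$ given by \eqref{eq:bij} is holomorphic. It lifts the morphism $Z_D\to\A_2$ through the Hilbert modular surfaces, which are finite over $\A_2$, so it is algebraic. It commutes with all automorphisms of $\C$, since $\iota$ is defined on the scheme $B$. Hence it is defined over $\Q$. The induced morphism $Z_D/\Gm\to Y$ is a bijection between normal surfaces in characteristic $0$, and is therefore an isomorphism.
\end{proof}

\begin{remark}
For $D=5$ we have $u=1$ and $v$ linear. The solutions of \eqref{eq:main} are $w=h+ev^2$, $q=h^2$, $P=(t+e^2)v^2+2eh$. After removing square factors, the equation of $Y_-(5)$ is
\[
z^2=\disc_t\bigl((t+e^2)v^4+4ehv^2+4h^2\bigr).
\]
Setting $e=1$ and $v=t+6g+1$, and replacing $h$ by $-32h$, gives the coordinates $(g,h)$ of \cite{EK}.
\end{remark}

\section{Method of computation}\label{sec:method}

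The number of variables in Theorem~\ref{thm:main} grows with $D$. When $\sH_D$ is rational, a smaller model can be obtained from a better-adapted family of K3 surfaces. Following \cite{EK}, let $L_D=E_8(-1)^2\oplus\sO_D$, where $\sO_D$ carries twice the norm form, and let $U$ be the hyperbolic plane.

\subsection{The double cover}

\begin{theorem}\label{thm:cover}
Let $D\ge5$, and let $K$ be finitely generated of transcendence degree $2$ over $\Q$. Let $X$ be a K3 surface over $K$ with $\NS(X)\cong L_D$ and trivial Galois action on $\NS(X)$. Suppose that for distinct embeddings $\sigma,\sigma'\colon K\to\C$ no isomorphism $X_\sigma\to X_{\sigma'}$ induces the identity of $\NS(X)$. Then
\[
\Q(\sH_D)=K,\qquad \Q(Y_-(D))=K\bigl(\sqrt{\delta(X)}\bigr).
\]
\end{theorem}

\begin{proof}
The lattice $L_D$ contains $E_8(-1)^2\oplus\langle2\rangle\cong U\oplus E_8(-1)\oplus E_7(-1)$. So $L_D=U\oplus E_8(-1)\oplus N(-1)$, where $N\supset E_7$ has rank $8$ and discriminant $D$. Since $D>4$, all roots of $N$ lie in $E_7$. Hence $X$ has an elliptic fibration with fibers $\II^*$ and $\III^*$. It is defined over $K$, because every smooth rational curve on $X$ is. By \eqref{eq:E8E7}, $X\cong X_{P,q}$ over $K$. If $\Delta$ vanished, a further reducible fiber would give a sublattice of $L_D$ of rank $18$ and discriminant $-4$; so $\Delta\ne0$. The group $\NS(X)/L$ is generated by a section $R$ of height $D/2$, and $(P,q)$ defines a point of $\sH_D(K)$.

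Suppose that $\sigma$ and $\sigma'$ take this point to the same complex point. A scaling then gives an isomorphism $X_\sigma\to X_{\sigma'}$ that is the identity on $L$ and takes $R$ to $\pm R$. After composing with $y\mapsto-y$ if necessary, it is the identity on $\NS(X)$, so $\sigma=\sigma'$. Therefore the absolute Igusa invariants generate $K$, and $K=\Q(\sH_D)$.

The points of $Z_D$ above $(P,q)$ are $(\pm R,\pm\sqrt\Delta)$, and $-1\in\Gm$ changes both signs. By Theorem~\ref{thm:main} the generic fiber of $Y_-(D)\to\sH_D$ is thus the spectrum of $K(\sqrt\Delta)$. We conclude by \eqref{eq:delta}.
\end{proof}

\subsection{Choice of fibration}

Each lattice $N$ in the following table has rank $16$ and discriminant $D$. The last column displays a vector of $N^*$ of norm $4+2/D$, by the norms of its components, which are minimal vectors in their classes.
\[
\begin{array}{c|c|c}
D&N&4+2/D\\ \hline
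104&A_{12}\oplus A_3\oplus A_1&36/13+3/4+1/2\\
120&A_9\oplus A_2\oplus D_5&21/10+2/3+5/4\\
140&A_6\oplus A_4\oplus D_6&12/7+4/5+3/2\\
165&A_{10}\oplus A_4\oplus A_2&28/11+4/5+2/3\\
168&A_6\oplus A_5\oplus D_5&10/7+4/3+5/4
\end{array}
\]
For $D=165$ this vector generates $N^*/N$. For even $D$ it generates a nondegenerate subgroup of order $D/2$, whose orthogonal complement has order $2$ and, by Milgram's formula, norm $-1/2$. So $U\oplus N(-1)$ has the discriminant form of $L_D$, and these lattices are isomorphic by \cite[Corollary 1.13.3]{Ni}.

\begin{corollary}\label{cor:method}
Let $D,N$ be as in the table, and let $K_0$ be the field of rational functions over $\Q$ in two parameters. Let $X$ be an elliptic K3 surface over $K_0$ with nonconstant $j$-invariant and three marked fibers over rational points, whose root lattices contain the summands of $N$. Let $K$ be the field of definition of their components. Assume that
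\begin{enumerate}
\item[(a)] the parameters are determined by the geometric isomorphism class of the elliptic surface with its marked fibers;
\item[(b)] no element of $\mathrm{Gal}(K/K_0)$ permutes the components as the inversion $y\mapsto-y$ does.
\end{enumerate}
Then $X_K$ satisfies the hypotheses of Theorem~\ref{thm:cover}, and the root lattice of the fibration is exactly $N$.
\end{corollary}

\begin{proof}
By (a) the family has two moduli, so the Picard number is at most $18$. As $D$ is fundamental, $L_D$ has no proper even overlattice. Hence $\NS(X)=U\oplus N(-1)$. An isomorphism $X_\sigma\to X_{\sigma'}$ that is the identity on this lattice preserves the fibration, the zero section and the marked fibers. By (a), $\sigma$ and $\sigma'$ differ by some $\gamma\in\mathrm{Gal}(K/K_0)$. The isomorphism is then an automorphism of the elliptic surface fixing three points of the base, so it is the identity or the inversion. It permutes the components as $\gamma$ does, and (b) gives $\gamma=1$.
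\end{proof}

Condition (b) holds whenever some marked fiber $\I_n$ with $n\ge3$ has $\kappa\sim1$ over $K_0$.

\subsection{Plane models}\label{sec:plane}

Four of our families are double planes branched along sextics, fibered by the lines through a double point $o$ of the sextic. On the blowup at $o$, the branch curve consists of a section $\ell$, a trisection $\Gamma$, and possibly a fiber $\Lambda$. Locally on the base the surface is $y^2=x\Phi$, where $\ell$ is $x=0$ and $\Phi=\sum_{i=0}^3\Phi_i(t)x^i$. Putting $\xi=\Phi_0/x$ gives
\[
y^2=\xi^3+\Phi_1\xi^2+\Phi_0\Phi_2\xi+\Phi_0^2\Phi_3,
\]
with discriminant $\Phi_0^2\disc\Phi$. So where $\Phi_0=0\neq\Phi_1$, the fiber is $\I_n$ with
\[
n=2\ord\Phi_0+\ord\disc\Phi,\qquad\kappa\sim\Phi_1 .
\]
In each example the fibers have total Euler number greater than $12$, so the double plane is a K3 surface.

The passage to the Weierstrass model consists of elementary transformations at the points where $\ell$ meets the rest of the branch curve. In our examples these points lie in the marked fibers, with fixed multiplicities, and $\Gamma$ is unramified over the base wherever it meets $\ell$. Each transformation is then undone by one centered at the unique singular point of the trisection in that fiber. Hence the marked elliptic surface determines $(o,\ell,\Gamma,\Lambda)$ up to projective equivalence. This is how we verify (a).

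The polynomial identities stated below can be checked by expanding both sides. The notation is local to each section.

\section{Discriminant $104$}

\subsection{Parametrization}

Let $K_0=\Q(j,k)$, and put
\begin{gather*}
i=j+k+1,\quad\alpha=-k-2,\quad\beta=jk+k+1,\quad\gamma=-j^2k,\quad\mu=i^2\beta/(4\gamma),\\
\ell=(t^2+\alpha t+\beta)x-t^2,\\
\Gamma=\gamma x^3-\bigl((\beta+i\alpha)t+i\beta\bigr)x^2+\bigl((i-\alpha)t^2-\beta t\bigr)x+t^3+\mu\ell .
\end{gather*}
Let $X$ be $y^2=\beta\gamma\,\ell\,\Gamma$, fibered over the $t$-line; here $o$ is the node of the cubic $\ell$. We have
\[
\Gamma|_{\ell=0}=x^3(t-1)^2(t+j-k-1),\qquad\Gamma|_{t=0}=\gamma x\bigl(x-i\beta/(2\gamma)\bigr)^2 .
\]
So the fibers at $0$, $1$ and $k+1-j$ are at least $\I_{13}$, $\I_4$ and $\I_2$, and $\kappa_0\sim1$. At the point of $\ell$ with $t=1$ we have $\ell_x\Gamma_x=-\beta\bigl(ki^2+4j(k+1)\bigr)/4$. Hence $\kappa_1\sim1+4j(k+1)/(ki^2)$.

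The plane configuration determines the coordinates. Indeed, $x=0$ is the tangent to $\ell$ at its point over $t=0$, and the line at infinity joins $o$ to the remaining intersection of this tangent with $\ell$. The second marked fiber scales $t$, and the shape of the equation of $\ell$ scales $x$. So $\alpha$ and $\beta$, and with them $j$ and $k$, are determined. Corollary~\ref{cor:method} applies with $K=\Q(g,h)$, where $g^2=1+4j(k+1)/(ki^2)$ and $h=2j/i$. Conversely,
\[
k=\frac{h(2-h)}{g^2-1},\qquad j=\frac{h(k+1)}{2-h}.
\]

\subsection{The double cover}

\begin{theorem}
Over $\Q$, the surface $\sH_{104}$ is birational to the $(g,h)$-plane, and $Y_-(104)$ to its double cover
\[
z^2=(1-g^2-h^2)\bigl(64g^4-(13h^4-8h^3+8h^2-96h+144)g^2+(h^3-h^2+4)^2(2h^2-6h+5)\bigr).
\]
\end{theorem}

\begin{proof}
Put $t=sx$, so that $X$ becomes $y^2=\beta\gamma\,q_1q_2$ with $q_1=\ell/x$ and $q_2=\Gamma/x$ quadratic in $x$. This fibration over the $s$-line has a section with $x=0$. We find
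\begin{gather*}
\disc q_1=s^2\bigl((s-\alpha)^2-4\beta\bigr),\qquad\disc q_2=\mu^2s\,\Theta(s-\alpha+h^2k),\\
\Theta(\zeta)=(\zeta^2-4\beta)(\zeta+\alpha)-h^2k\,\zeta(\zeta-2i).
\end{gather*}
Moreover $\disc\Theta=16k(k+1)(k+2h-h^2)^2(2-h)^{-3}H$, where
\[
H=h(4-20h-3h^2+2h^3-2h^4)k^2+(8-44h-18h^2-13h^3)k-64h .
\]
The roots $s=\alpha\pm2\sqrt\beta$ of $b'$ are simple, since no reducible fiber lies over an irrational point. So the only multiple root is $s=0$, where $b\ne0$ and $\kappa\sim1$. Lemma~\ref{lem:two} gives $\delta(X)\sim\beta\disc\Theta$. As $\beta=(k+1)(2-h+hk)/(2-h)$, we get $\delta(X)\sim k(2-h+hk)H$. Finally $(2-h+hk)/k=(g^2+h^2-1)/h$, and $-h(2-h)^2H/k^2$ is the second factor in the statement.
\end{proof}

\section{Discriminant $120$}\label{sec:120}

\subsection{Parametrization}

The following construction also serves for $D=168$. Let $\Gamma_0$ be $x_0^2x_1$ or $x_1^3$, and put
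\[
\ell=x_0x_2-x_1^2,\qquad\Lambda=x_1-x_2-r(x_0-x_1),\qquad\Gamma=\Gamma_0+(m_0x_0+m_1x_1+m_2x_2)\,\ell .
\]
Write $m(t)=m_0+m_1t+m_2t^2$. Let $X$ be $y^2=-r\Lambda\ell\Gamma$, with $o=(1:1:1)$. Substituting $(x_0,x_1,x_2)=(1+x,t+x,t^2+x)$ and removing a square gives
\[
y^2=-r(1-t)(t-r)\,x\,\Gamma,\qquad\Gamma=\Gamma_0+x(1-t)^2\bigl(m(t)+m(1)x\bigr).
\]
We mark the fibers at $0,\infty,r$, and note that $\kappa_\infty\sim rm_2$. Suppose that $\Gamma$ is simply tangent to the fiber $t=r$ at $x=\xi$. By Tate's algorithm this fiber is then $\I_1^*$, and its components are defined over the extension given by a square root of $-r(1-r)\xi\,\Gamma_t(\xi,r)$. The coordinates are determined by the conic $\ell$ and its points $o$, $(1:0:0)$, $(0:0:1)$. So the marked surface determines $r$ and $\xi$.

For $D=120$ take $\Gamma_0=x_0^2x_1$, and put
\begin{gather*}
u=h^2+h,\quad\rho=3u+1+(u-1)g^2,\quad n=g^2-(2u+1)^2,\\
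r=\frac{4u^3}{\rho},\quad f=\frac{\rho(g^2-2u-1)}{n^2},\quad c=\frac{g^2\rho^3}{un^4},\quad m(t)=f^2+2f-(f^2+c)t+ct^2 .
\end{gather*}
The surface is defined over $K_0=\Q(r,u)=\Q(g^2,u)$, and
\[
\Gamma|_{t=0}=x(x+f+1)^2,\qquad\Gamma|_{t=r}=(x+u)^2(x+r/u^2),\qquad(1-r)\Gamma_t(-u,r)=\frac{r(u-1)^4(4u+1)}{4u^3}.
\]
So the marked fibers are at least $\I_3$, $\I_{10}$ and $\I_1^*$. Their components are defined by square roots of $1$, $rc\sim g^2$ and $4u+1$ respectively. Corollary~\ref{cor:method} applies with $K=\Q(g,h)$.

\subsection{The double cover}

\begin{theorem}\label{thm:120}
Over $\Q$, the surface $\sH_{120}$ is birational to the $(g,h)$-plane, and $Y_-(120)$ to its double cover
\[
z^2=-\bigl((u-1)g^2+3u+1\bigr)\bigl(g^6-(15u+1)g^4+u(27u^2+39u+11)g^2+u^2(u+1)\bigr),\qquad u=h^2+h .
\]
\end{theorem}

\begin{proof}
Put $x_1=1$ and $x_2=s$. Then $q_1=-r\Lambda\ell$ and $q_2=\Gamma$ are quadratic in $x_0$, and $q_1$ has rational roots. In \eqref{eq:jac} we get $b'=r^2(s-1)^2(s-r)^2\Theta(s)$ with $\Theta=\disc q_2$. The fibers at $s=1$ and $s=r$ are $y^2=r^2(x_0-1)^2\Gamma$ and $y^2=r(rx_0-1)^2\Gamma$. At $x_0=1$ and $x_0=1/r$ respectively, $\Gamma=\Gamma_0$ is a nonzero square. So for either choice of $\Gamma_0$, if $\Theta$ has no multiple root other than $1$, Lemma~\ref{lem:two} gives
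\begin{equation}\label{eq:conic}
\delta(X)\sim r\cdot\disc(\text{radical of }\Theta).
\end{equation}
Here $\Theta=m(s)^2+4(m_1+cs)$. The maps $\omega=m(s)/2$ and $s=-(\omega^2+m_1)/c$ identify its roots with those of
\[
(\omega-f)\bigl(\omega^3+f\omega^2-c\omega-c(f+2)\bigr),
\]
and $s=1$ corresponds to $\omega=f$. The cubic has discriminant $4cH$, where
\begin{align*}
H&=c^2-(2f^2+18f+27)c+f^3(f+2)\\
&=-\rho^3(4u+1)^2u^{-2}n^{-6}\bigl(g^6-(15u+1)g^4+u(27u^2+39u+11)g^2+u^2(u+1)\bigr).
\end{align*}
Since $rc$ is a square in $K$, we have $\delta(X)\sim H$.
\end{proof}

\section{Discriminant $140$}

\subsection{Parametrization}

Let $K_0=\Q(k,\nu)$, and put $\alpha=2(k-1)(\nu-1)$ and $\epsilon=(k-1)^2+2k\alpha$. Let $X$ be $y^2=\Lambda\ell\Gamma$, where $o=(0:0:1)$ and
\begin{gather*}
\ell=x_0+x_1+x_2,\qquad\Lambda=x_0+\nu x_1,\\
\Gamma=(\alpha x_0x_1+x_0x_2+kx_1x_2)^2+x_2^2(\epsilon x_0x_1+x_0x_2+k^2x_1x_2).
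\end{gather*}
The quartic $\Gamma$ has cusps at $(0:1:0)$ and $(1:0:0)$, and
\begin{gather*}
\Gamma|_{x_0=0}=k^2x_1x_2^2\ell,\qquad\Gamma|_{x_1=0}=x_0x_2^2\ell,\qquad\Gamma|_{\ell=0}=2(k-1)\alpha x_0^2x_1\Lambda,\\
\Gamma(-\nu,1,x_2)=(x_2-\nu+1)Q(x_2),\qquad Q=(k^2-\nu)x_2^2-2k\nu\alpha x_2-2(k-1)\nu^2\alpha .
\end{gather*}
So the fibers $x_0=0$ and $x_1=0$ are at least $\I_7$ and $\I_5$, with $\kappa\sim\nu$ and $\kappa\sim1$. The fiber $\Lambda=0$ is $\I_2^*$. Its far components correspond to the roots of $Q$, and $\disc Q\sim\nu(\nu-1)(k^2-1)$.

The two cusps, the point $o$ and the line $\ell$ determine the coordinates, and hence $k$ and $\nu$. Corollary~\ref{cor:method} applies with $K=K_0\bigl(\sqrt\nu,\sqrt{(\nu-1)(k^2-1)}\bigr)$. This field is $\Q(r,s)$, where
\[
k=\frac{rs+1}{rs-1},\qquad\nu=\frac{(r+s)^2}{(r-s)^2}.
\]

\subsection{The double cover}

\begin{theorem}
Over $\Q$, the surface $\sH_{140}$ is birational to the $(r,s)$-plane, and $Y_-(140)$ to its double cover
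\begin{align*}
z^2={}&\bigl(r^2s^2(r+s)^2-(r^2s^2+r^2+3rs+s^2)^2\bigr)\\
&\cdot\bigl(r^2s^2(r-s)^4-(13r^2s^2-18rs-27)(r-s)^2+128rs(rs+1)\bigr).
\end{align*}
\end{theorem}

\begin{proof}
Put $x_2=1$ and $x_0=t$, and regard $q_1=\Lambda\ell$ and $q_2=\Gamma$ as quadratics in $x_1$. Then \eqref{eq:jac} gives
\begin{gather*}
b=\nu^2\,\Gamma(t,-t-1,1)\,\Gamma(t,-t/\nu,1),\qquad b'=\bigl((\nu-1)t+\nu\bigr)^2\Theta,\\
\Theta=(\epsilon t+k^2)^2+4t(\alpha t+k)\bigl((\epsilon-\alpha)t+k^2-k\bigr).
\end{gather*}
Set
\[
H_1=(8k^2-12k+5)\nu^2-(5k^2-4k+1)\nu+k^2,\qquad H_2=8k\alpha^2+(8k^2-20k-1)\alpha+2(k+1)^3 .
\]
Then $Q(\nu-1)=-(\nu-1)H_1$ and $\disc\Theta=-16k^6\bigl((k-1)^2+k\alpha\bigr)^2\alpha H_2$.

At $\infty$ the form $b'$ has a triple zero and $b\ne0$, so $\kappa_\infty\sim1$ over $K$. At $t_0=-\nu/(\nu-1)$ we have $\Theta(t_0)\sim(4(k-1)^2\nu^3-H_1)^2\ne0$. By the formulas for $\Gamma$ on $\ell$ and $\Lambda$, the two factors $\Gamma$ in $b$ have simple zeros at $t_0$. Their leading coefficients in the parameter $(\nu-1)t+\nu$ are $-1$ and $-\nu H_1$ up to squares. So $b_2\sim H_1$ over $K$, and Lemma~\ref{lem:two} gives $\delta(X)\sim-\alpha H_1H_2$. In terms of $r$ and $s$, the square classes of $-H_1$ and $\alpha H_2$ are the two factors in the statement.
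\end{proof}

\section{Discriminant $165$}

\subsection{Parametrization}

Let $K_0=\Q(\varphi,\gamma)$ and $\eta=(\gamma^2-\gamma+\varphi)/(1-4\varphi)$. With $d=t-1$, define polynomials in $t$ by
\[
c=1+(\varphi+\gamma)d+\eta d^2,\qquad e=t^2(1+\varphi d),\qquad f=t^3\bigl(1+(1+\varphi-\gamma)d-4\eta\varphi d^2\bigr).
\]
Then $e^2-cf$ is divisible by $d^3$, and
\[
\pi=(e^2-cf)/d^3,\qquad b=(e-c^2)/d,\qquad a=(b^2-\pi d)/c=(c^3-2ce+f)/d^2
\]
are polynomials of degrees $4,3,4$. We have $\pi=4\eta^2\varphi\,t^3(t-t_1)$ for some $t_1\in K_0$. Let $X$ be
\[
y^2=x^3+ax^2+2b\pi x+c\pi^2 .
\]
The cubic has discriminant $\pi^3\Delta_1$, where
\[
d^3\Delta_1=4f^2+(20ce-c^3)f-32e^3+13c^2e^2-4c^4e .
\]
The right side is divisible by $t^2$. It has degree at most $10$, because $\deg(f+4ce)\le4$. So $\Delta_1=t^2M$ with $\deg M\le5$. For $(\varphi,\gamma)=(1,2)$ we get $c=1+3d-d^2$, $e=t^3$, $t_1=15/4$ and $M(1)=189$. This example shows that in general $M(1)\neq0$, and that $a$ is nonzero at the three distinct points $0,\infty,t_1$. The fibers there are thus at least $\I_{11}$, $\I_5$ and $\I_3$. Their classes $\kappa$ are $c(0)$, $\eta$ and $c(t_1)$, since $ac=b^2$ at these points.

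Multiplying the values of $\pi d^3=e^2$ at the two roots of $c$ gives $c(t_1)\sim\eta\,c(0)$. So each Galois element reverses an even number of the three cycles of components, while the inversion reverses all three. This proves (b).

For (a), regard $\pi$ as a quintic form. Its divisor is determined by the marked fibers. There is at most one translation of $x$ by a quartic form that puts the equation in the above shape, since it must move the double root modulo $\pi$ to $0$. So $c$, $d=(b^2-ac)/\pi$ and $e=bd+c^2$ are determined up to scalars. The root of $d$ then fixes $t$, and $c(1)=e(1)=1$ fixes $\varphi$ and $\gamma$.

Now put
\[
\varphi=\frac{1-(j+k)^2}{4},\qquad\gamma=\frac{1+k(j+k)}{2},\qquad k=\frac{s^2+1}{2s}.
\]
Then $c(0)=j^2/4$ and $\eta=(k^2-1)/4$. Corollary~\ref{cor:method} applies with $K=K_0(j,\sqrt\eta)=\Q(j,s)$.

\subsection{The double cover}

\begin{theorem}
Over $\Q$, the surface $\sH_{165}$ is birational to the $(j,s)$-plane, and $Y_-(165)$ to its double cover
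\[
z^2=j^2F_3^2-(F_1^3+6jF_1F_2)F_3-3F_1^2F_2^2-16jF_2^3,
\]
where $k=(s^2+1)/(2s)$ and
\[
F_1=j^2+k^2+11,\quad F_2=3j(k^2-1)+32k,\quad F_3=(27k^2+5)j^2+64jk+27k^4-274k^2-9 .
\]
\end{theorem}

\begin{proof}
We compare $X$ with the rational elliptic surface
\[
X'\colon\ y^2=4\xi^3-3c\xi^2-6e\xi+f+4ce ,
\]
whose cubic has discriminant $-108\,t^2d^3M$. By Corollary~\ref{cor:method}, $M$ has degree $5$ and is prime to $\pi$. So $X'$ has fibers $\I_2,\I_2,\I_3$ at $0,\infty,1$. Their classes $\kappa$ are $-3c(0)$, $-3\eta$ and $9$, with product a square in $K$.

At a root of $M$, let $\xi$ be the multiple root of the cubic of $X'$. Then $e=2\xi^2-c\xi$ and $f=8\xi^3-11c\xi^2+4c^2\xi$, so $\pi d^3=4\xi(\xi-c)^3$. After scaling $x$ by $(\xi-c)^2/d^2$, the cubic of $X$ becomes $(x+4\xi)^2(x+c)$. As this fiber of $X$ is irreducible, there are two possibilities. If $c=4\xi$, both surfaces have a fiber of type $\II$. Otherwise both have an $\I_1$, with $\kappa\sim c-4\xi$ for $X$ and $\kappa\sim-3(c-4\xi)$ for $X'$. The number of fibers $\I_1$ is odd, so Proposition~\ref{prop:root} gives
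\[
\delta(X)\sim-3\,\delta(X').
\]

To compute $\delta(X')$, put $\xi=t(1+u)$, $v=u/d$ and $\psi=1-2\varphi-\gamma$. Then $X'$ is birational to the double cover $X''$ of $\Proj^1\times\Proj^1$ given by $y^2=C_0+C_1v+C_2v^2$, where
\[
C_0=\psi^2-6(\varphi+\eta)u-3\eta u^2,\qquad C_1=6\psi+3(4-\varphi-\gamma)u+4u^2,\qquad C_2=9+4u .
\]
Let $Q=C_1^2-4C_0C_2$. With $\omega=16u+3F_1$ we have
\[
256\,Q=u\,(\omega^3-3F_1\omega^2-12jF_2\omega+4j^2F_3).
\]
The cubic in $\omega$ has discriminant $-432H$, where $H$ is the right side of the equation in the theorem. The quartic $Q$ has distinct roots, so $X''$ is smooth.

The open set $t\ne0,1,\infty$, $\xi\ne t,\infty$ of $X'$ is isomorphic to the open set $u,v\ne0,\infty$, $u+v\ne0$ of $X''$. All the removed curves are defined over $K$. Indeed, on $X'$ they are the zero section, fiber components, and the sections $\xi=t$, $y=\pm\psi td$. On $X''$ the locus $u=0$ is $y=\pm(\psi+3v)$, and the other loci are geometrically irreducible. Hence $\delta(X')$ and $\delta(X'')$ both equal the determinant of the Galois action on the rational Picard group of the open set.

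Finally, $X''$ is a conic bundle over the $u$-line. Its singular fibers lie over the roots of $Q$, and their components are defined by $\sqrt{C_2}$. So $\delta(X'')$ is $\disc Q$ times the product of the values of $C_2$ at these roots. That product is $16\,C_1(-9/4)^2$, a nonzero square. Therefore $\delta(X')\sim-432H$ and $\delta(X)\sim H$.
\end{proof}

\section{Discriminant $168$}

\subsection{Parametrization}

We use the construction of Section~\ref{sec:120} with $\Gamma_0=x_1^3$ and
\begin{gather*}
u=1-h^2,\quad v=\frac{h^2-g^2}{1-h^2},\quad n=u+4v,\quad\rho=n-uv,\\
r=\frac{\rho}{4v^2},\quad e=\frac{2\rho(2v+1)}{n^2},\quad c=\frac{16v^2\rho g^2}{n^4},\quad m(t)=e^2+(2e-e^2-c)t+ct^2 .
\end{gather*}
The surface is defined over $K_0=\Q(r,v)=\Q(g^2,h^2)$, and
\[
\Gamma|_{t=0}=x(x+e)^2,\qquad\Gamma|_{t=r}=(x+rv)^2(x+r/v^2),\qquad(1-r)\Gamma_t(-rv,r)=\frac{r^2(v-1)^4h^2}{4v^3}.
\]
So the fibers at $0,\infty,r$ are at least $\I_7$, $\I_6$ and $\I_1^*$. Their components are defined by square roots of $1$, $rc\sim g^2$ and $h^2$ respectively. Corollary~\ref{cor:method} applies with $K=\Q(g,h)$.

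\subsection{The double cover}

\begin{theorem}
Over $\Q$, the surface $\sH_{168}$ is birational to the $(g,h)$-plane, and $Y_-(168)$ to its double cover
\[
z^2=(uv-u-4v)\bigl((2v+1)u^2+(13v^3+33v^2+11v-1)u+4v(16v^4+28v^3+27v^2+6v-1)\bigr),
\]
where $u=1-h^2$ and $v=(h^2-g^2)/(1-h^2)$.
\end{theorem}

\begin{proof}
In the notation of the proof of Theorem~\ref{thm:120}, we now have $\Theta=m(s)^2-4e^2s$. The maps $\omega=m(s)/(2e)$ and $s=\omega^2$ identify its roots with those of
\[
(\omega-1)\bigl(c\omega^3+c\omega^2+(2e-e^2)\omega-e^2\bigr).
\]
The cubic has discriminant $4ce^2H$, where $H=c^2+(1-10e-2e^2)c+e(e-2)^3$. Since $rc$ is a square in $K$, formula \eqref{eq:conic} gives $\delta(X)\sim H$. Substituting for $c$ and $e$, and using $g^2=1-u-uv$, we find that $H$ is $16h^4n^{-6}$ times the right side of the stated equation.
\end{proof}

\end{document}
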